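# The horizontal distribution of the zeros of $\zeta^{(k)}$ down to the scale $1/\log T$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that $\zeta^{(k)}(s)$ has $(1+o(1))\,kT/(2\pi\delta)$ zeros with $\operatorname{Re}s>\frac12+\delta$ and $0<\operatorname{Im}s\le T$, whenever $\delta\to0$ and $\delta\log T\to\infty$. This proves the assertion $m(a)\to1$ in Soundararajan's conjecture on the zeros of $\zeta'$, with the rate $1/a$ predicted by Mezzadri. We also show that the limiting radial density of the critical points of a CUE characteristic polynomial has total mass one, which solves a problem of Dueñez, Farmer, Froehlich, Hughes, Mezzadri and Phan. Finally, we deduce the whole of Soundararajan's conjecture from the Riemann and GUE hypotheses.

## 1. Introduction

Fix $k\ge1$. Let $N_k(T)$ count the zeros $\beta_k+i\gamma_k$ of $\zeta^{(k)}$ with $0<\gamma_k\le T$, with multiplicity. Berndt [B] proved that
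$$N_k(T)=\frac T{2\pi}\log\frac T{4\pi e}+O(\log T).\tag{1}$$
Let $N_k^+(\delta,T)$ count those with $\beta_k>\frac12+\delta$, and $N_k^-(\delta,T)$ those with $\beta_k<\frac12-\delta$.

Let $m^-(a)$ and $m^+(a)$ be the lower and upper limits, as $T\to\infty$, of the proportion of zeros of $\zeta'$ with $\beta_1\le\frac12+a/\log T$. Soundararajan [So] conjectured that $m^-=m^+=:m$, that $m$ is continuous and positive on $(0,\infty)$, and that $m(a)\to1$ as $a\to\infty$. The last assertion says that $1/\log T$ is the true horizontal scale of these zeros.

### Previous results

* Levinson and Montgomery [LM] proved that $N_k^\pm(\delta,T)\ll\delta^{-1}T\log\log T$. This locates almost all zeros only when $\delta\log T/\log\log T\to\infty$.
* Conrey and Ghosh [CG] and Guo [Gu] showed that a positive proportion of the zeros of $\zeta'$ lie to the right of $\frac12+a/\log T$.
* Soundararajan proved $m^-(a)>0$ for $a>2.6$ under the Riemann hypothesis (RH). Zhang [Z] proved it unconditionally for large $a$. Feng [F] and Radziwiłł [R] treated small $a$ under hypotheses on the gaps between zeros of $\zeta$.
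* The best asymptotic result I know is due to Lester [L1]. It gives $N_1^+(\delta,T)\sim T/(2\pi\delta)$ for $(\log T)^{-1/3+\varepsilon}\le2\delta\le(\log\log T)^{-2}$. This range accounts for a proportion $o(1)$ of the zeros.

For the random matrix analogue, let $U$ be Haar distributed in $U(N)$, with $N>k$, and put $Z(z)=\det(I-zU^*)$. Let $Q(\cdot\,;N)$ be the density of $N(1-|z'|)$, where $z'$ is a uniformly chosen zero of $Z'$.

Mezzadri [M] computed the density of these zeros at fixed $|z|<1$ (see also [SW]), and from it obtained the tail law $1/a$. Dueñez et al. [D] studied $Q=\lim_N Q(\cdot\,;N)$ near $0$. They record as an unsolved problem whether $\int_0^\infty Q=1$.

### New results

**Theorem 1.** Fix $k\ge1$ and $\varepsilon,A>0$. Uniformly for $1/\log T\le\delta\le1/32$, with $a=\delta\log T$,
$$N_k^+(\delta,T)=\frac{kT}{2\pi\delta}\Big(1+O\big(a^{-1/2+\varepsilon}+\delta^{1-\varepsilon}\big)\Big),\qquad N_k^-(\delta,T)\ll a^{-A}\,T\log T .$$

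Together with (1), this gives the following.

**Corollary 2.** Unconditionally, as $a\to\infty$,
$$m^\pm(a)=1-\frac1a+O(a^{-3/2+\varepsilon}).$$
For every $k$ and every $\phi(T)\to\infty$, almost all zeros of $\zeta^{(k)}$ satisfy $|\beta_k-\frac12|\le\phi(T)/\log T$. This fails if $\phi$ is bounded.

**Theorem 3.** Fix $k\ge1$ and $\varepsilon>0$. Uniformly for $1/N\le\delta\le1/32$, the expected number of zeros of $Z^{(k)}$ in $|z|<1-\delta$ is
$$\frac k\delta\Big(1+O\big((N\delta)^{-1/2+\varepsilon}+\delta^{1/2-\varepsilon}\big)\Big).$$

The *GUE hypothesis* says that, for $t$ uniform in $[0,T]$, the points $(\gamma-t)\log T/2\pi$ converge in distribution to the sine process. Here $\gamma$ runs over the ordinates of the zeros of $\zeta$.

**Theorem 4.** (i) The densities $Q(\cdot\,;N)$ converge locally uniformly on $(0,\infty)$ to a smooth function $Q$. It satisfies $\int_0^aQ>0$ for every $a>0$, and
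$$\int_0^\infty Q=1,\qquad \int_a^\infty Q=\frac1a+O(a^{-3/2+\varepsilon})\quad(a\ge1).$$

(ii) Under RH and the GUE hypothesis, $m^-(a)=m^+(a)=\int_0^aQ$ for every $a>0$. So these hypotheses imply all of Soundararajan's conjecture.

Only Theorem 4(ii) is conditional. I do not prove unconditionally that $m(a)$ exists, or that $m^-(a)>0$ for small $a$.

### Method

Grover, Mezzadri and Simm [GMS] compute joint moments of higher derivatives by differentiating shifted moments. The shifted moments are governed by $\prod(1-z_iw_j)^{-1}$ for the CUE and by $\prod\zeta(2\sigma+\alpha_i+\beta_j)$ for $\zeta$. Near the unit circle and the critical line, both rescale to the same Cauchy kernel. For $\zeta$ they let $T\to\infty$ first, and in general they assume the Lindelöf hypothesis.

This kernel also appears here at the level of distributions, where its logarithm is a Gaussian covariance. The Gaussian approximation holds unconditionally and down to the scale $1/\log T$ (§3). Central limit theorems for the first logarithmic derivative are due to Lester [L2] and Ge [Ge].

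As in [LM, L1], zeros are counted through a logarithmic mean, here that of $|\zeta^{(k)}/\zeta|$. The obstacle is that the logarithm could be very negative on a small set. Higher derivatives remove this obstacle, even for $k=1$. Their joint law shows that $\zeta^{(k)}/\zeta,\dots,\zeta^{(k+4)}/\zeta$ are very rarely all small, and if one of them is not small then potential theory controls the logarithm nearby (§5). The remaining event is handled by the functional equation (§4).

## 2. Set-up

We treat two random functions together:

* **(Z)** $L=\log T$ and $F(w)=\zeta(\frac12+it+w)$, with $t$ uniform on $[T,2T]$;
* **(U)** $L=N$ and $F(w)=Z(1-w)$.

For $1/L\le\delta\le\frac12$, put $a=\delta L$. Put $\kappa=a^{-1}+\delta^2$ in case (Z), and $\kappa=a^{-1}+\delta$ in case (U). Define
$$X_j(w)=\delta^j\Big(\frac{F'}F\Big)^{(j-1)}(w),\qquad Y_j(w)=\delta^j\frac{F^{(j)}}F(w),\qquad S=\sup_{|w-\delta|\le\delta/2}|X_1(w)|\in[0,\infty].$$
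Then $Y_j=B_j(X_1,\dots,X_j)$, where $B_j$ is the complete Bell polynomial. The polynomial $B_j(x)-x_j$ depends only on $x_1,\dots,x_{j-1}$, and $B_j(x)-x_1^j$ has degree less than $j$.

Let $\ell_\delta=\{\delta(1+iu):-\frac18\le u\le\frac18\}$. We write $\langle\cdot\rangle_\ell$ for the average over a segment $\ell$. Implied constants may depend on fixed parameters such as $k,J,\eta,\varepsilon,A$, but not on $L$ or $\delta$. A quantity is *negligible* if it is $O_A(a^{-A})$ for every $A$. Since $a\le L$, negative powers of $T$ are negligible.

We use the following known results. Nontrivial zeros of $\zeta$ are written $\rho=\beta+i\gamma$.

**(F1) Selberg's density theorem** [T, Theorem 9.19(C)]. The number of $\rho$ with $\beta>\frac12+y$ and $0<\gamma\le3T$ is $\ll TLe^{-yL/4}$, uniformly for $y\ge0$.

**(F2) Selberg's identity** [T, Theorem 14.20], which is unconditional. Let $2\le x\le T$, $\frac12\le\operatorname{Re}s\le2$ and $\operatorname{Im}s\asymp T$. For $n\le x^2$ put $\Lambda_x(n)=\Lambda(n)\min(1,\log(x^2/n)/\log x)$, and let $D(s)=\sum_{n\le x^2}\Lambda_x(n)n^{-s}$. Then
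$$\frac{\zeta'}\zeta(s)=-D(s)+\frac1{\log x}\sum_\rho\frac{x^{\rho-s}-x^{2(\rho-s)}}{(s-\rho)^2}+O(1/T).$$

**(F3) Littlewood's lemma** [T, §§9.4, 9.9], [LM]. Let $G=\zeta$ or $G(s)=2^s(-\log2)^{-k}\zeta^{(k)}(s)$. For $\frac12\le\sigma\le1$ and $T/2\le T_1<T_2\le3T$,
$$2\pi\sum_{\substack{G(s)=0\\T_1<\operatorname{Im}s\le T_2}}(\operatorname{Re}s-\sigma)_+=\int_{T_1}^{T_2}\log|G(\sigma+it)|\,dt+O(L).$$

**(F4) Spira** [Sp]. All zeros of $\zeta^{(k)}$ of sufficiently large height satisfy $-\frac18\le\beta_k\le\frac{7k}4+2$.

**(F5) Diaconis–Shahshahani and Diaconis–Evans** [DE, Theorem 2.1]. The traces $\tau_n=\operatorname{Tr}U^{-n}$ are orthogonal, with $\mathbb E|\tau_n|^2=\min(n,N)$. Any mixed moment of the $\tau_n$ and $\bar\tau_n$ whose indices sum to at most $N$ equals the corresponding moment of independent centred complex Gaussians of variances $n$.

## 3. The joint law of the derivatives

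Fix $J\ge1$. Differentiating the logarithm of the Cauchy kernel in the shifts gives the matrix
$$\Sigma_{ij}=\partial_\alpha^i\partial_\beta^j\log\frac1{2+\alpha+\beta}\Big|_{\alpha=\beta=0}=\frac{(-1)^{i+j}(i+j-1)!}{2^{i+j}},\qquad1\le i,j\le J.$$
For $\xi\in\mathbb C^J$ put $q(y)=\sum_j\xi_j(-y)^j$. Then
$$\sum_{i,j}\xi_i\bar\xi_j\Sigma_{ij}=\int_0^\infty|q(y)|^2e^{-2y}\frac{dy}y,$$
so $\Sigma$ is positive definite. The centred complex Gaussian vector with covariance $\Sigma$ has a density $f_0$ and characteristic function $\psi_0(\xi)=\exp(-\frac14\sum\xi_i\bar\xi_j\Sigma_{ij})$.

**Lemma 5.** Fix $J$, $A$ and $0<\eta<\frac14$.

(a) For $1\le M\le a$ we have $\mathbb P(S>M)\ll M^{-A}$.

(b) Let $\delta\le\frac1{16}$ and $w\in\ell_\delta$, and put $\psi(\xi)=\mathbb E\exp(i\operatorname{Re}\sum_{j\le J}\xi_jX_j(w))$. For $|\xi|\le a^{1/2-\eta}$,
$$\psi(\xi)\ll(1+|\xi|)^{-A},\qquad\psi(\xi)-\psi_0(\xi)\ll\kappa(1+|\xi|)^3 .$$

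*Proof.* Both parts are trivial for bounded $a$, so let $a$ be large. Steps 1–4 treat case (Z).

**Step 1: approximation by a Dirichlet polynomial.** Take
$$x=\exp\big((\log a)^2/\delta\big)=T^{(\log a)^2/a}.$$
Then $x\le T^{1/100}$, and $x^{-\delta}$ is negligible.

Let $\mathcal B_\delta$ be the event that some $\rho$ has $\beta>\frac12+\frac\delta4$ and $|\gamma-t|\le\delta$. By (F1), $\mathbb P(\mathcal B_\delta)\ll ae^{-a/16}$. Outside $\mathcal B_\delta$, for $s=\frac12+it+w$ with $|w-\delta|\le\delta/2$, every $\rho$ satisfies
$$|s-\rho|\gg\delta+|t-\gamma|.\tag2$$

The numerators in (F2) are at most $2x^{-\delta/2}\max(1,x^{2\beta-1})$ in modulus. By (F1) and partial summation,
$$\sum_{0<\gamma\le3T}\max(1,x^{2\beta-1})\ll TL .$$
Also $\mathbb E(\delta+|t-\gamma|)^{-2}\ll1/(\delta T)$, and the zeros with $\gamma\notin(0,3T]$ have $\sum|t-\gamma|^{-2}\ll L/T$. Hence
$$\mathbb E\Big[\mathbf 1_{\mathcal B_\delta^c}\sup_{|w-\delta|\le\delta/2}|X_1(w)+\delta D(s)|\Big]\ll ax^{-\delta/2}+T^{-1/2}.\tag3$$
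By Markov's inequality, the supremum is negligible outside an event of negligible probability.

**Step 2: moments.** Let $W=\operatorname{Re}\sum_{n\le x^2}c_nn^{-it}$ with $|c_n|\le Bn^{-1/2}$. Define $\widetilde W$ by replacing $n^{-it}$ with $\theta(n)$, where $\theta$ is completely multiplicative and the $\theta(p)$ are independent and uniform on the unit circle.

We have $\sum|c_n|\le2Bx$, and distinct integers $n,n'\le x^{2m}$ satisfy $|\log(n/n')|\ge x^{-2m}$. Expanding the $m$th power therefore gives, with an absolute constant,
$$\mathbb EW^m=\mathbb E\widetilde W^m+O\big((2Bx^3)^m/T\big).\tag4$$

Apply this to the real and imaginary parts of $\delta D(s)$ on the circle $|w-\delta|=3\delta/4$, where $B\ll1$. Here $\widetilde W$ is a sum over primes of independent centred variables of size $O(\delta p^{-1/2-\delta/4}\log p)$. The squares of these bounds have sum $O(1)$.

By Hoeffding's inequality and (4), each fixed moment of $\delta D(s)$ is bounded on this circle. By Cauchy's formula, the same holds for its supremum over $|w-\delta|\le\delta/2$. With (3), this proves (a).

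**Step 3: characteristic functions.** Shifting $t$ by at most $1$ changes $\psi$ by $O(1/T)$, so take $w=\delta$. By (3) and Cauchy's estimates, $\psi(\xi)-\mathbb Ee^{iW}$ is negligible, where
$$W=\operatorname{Re}\sum_{2\le n\le x^2}\frac{\Lambda_x(n)}{\log n}\,q(\delta\log n)\,n^{-1/2-\delta-it}.$$
Since $|q(y)|e^{-y}\ll|\xi|ye^{-y/2}$, we may take $B=a$. The contribution $W_p$ of the powers of $p$ to $\widetilde W$ satisfies
$$|W_p|\ll|\xi|\,\delta\,p^{-1/2-\delta/2}\log p\ll|\xi|p^{-1/2}.\tag5$$
Hoeffding's inequality gives $\mathbb E|\widetilde W|^m\le(C|\xi|\sqrt m)^m$.

Let $m$ be the least even integer with $m\ge a^{1-\eta}$. Then $m\log(2ax^3)\ll La^{-\eta}\log^2a$. So the error in (4) is $O(T^{-1/2})$ for all moments up to order $m$. Taylor's theorem gives
$$\mathbb Ee^{iW}-\mathbb Ee^{i\widetilde W}\ll T^{-1/2}+\big(C'|\xi|/\sqrt m\big)^m,$$
which is negligible.

Now replace $\Lambda_x$ by $\Lambda$ in $\widetilde W$ and extend the sum to all $n\ge2$. The change has mean square $O(|\xi|^2x^{-\delta/2})$, and (5) remains true. So it suffices to prove the bounds in (b) for $\phi(\xi)=\prod_p\mathbb Ee^{iW_p}$, where now
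$$W_p=\operatorname{Re}\sum_{l\ge1}\frac{q(\delta l\log p)\,\theta(p)^l}{l\,p^{l(1/2+\delta)}}.$$

**Step 4: the Euler product.** Put $v_p=\mathbb EW_p^2$. The pole of $\zeta$ gives $\sum_p(\log p)^np^{-1-2\delta}=(n-1)!(2\delta)^{-n}+O_n(1)$. The terms with $l\ge2$ contribute $O(\delta^2|\xi|^2)$ to $\sum v_p$. Therefore
$$\sum_pv_p=\tfrac12\sum\xi_i\bar\xi_j\Sigma_{ij}+O(\delta^2|\xi|^2).$$
Moreover $|\mathbb Ee^{iW_p}-e^{-v_p/2}|\ll\sup|W_p|^3$. By (5), these errors sum to $O(\delta^3|\xi|^3)$. Thus $\phi-\psi_0\ll\delta^2(1+|\xi|)^3$.

For the decay, let $|\xi|$ be large and define $P$ by $\log P=\max(1/\delta,4\log|\xi|)$. For $p>P$, (5) gives $|W_p|\le1$, and so $|\mathbb Ee^{iW_p}|\le e^{-v_p/3}$.

By Mertens' theorem, the measure with masses $1/p$ at the points $\log p/\log P\in(1,2]$ tends to $dy/y$ as $P\to\infty$. The polynomial $y\mapsto q(y\,\delta\log P)$ has degree at most $J$, and its coefficient vector has norm at least $|\xi|$. Hence
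$$\sum_{P<p\le P^2}v_p\ge\tfrac12P^{-4\delta}\sum_{P<p\le P^2}\frac{|q(\delta\log p)|^2}p\gg P^{-4\delta}|\xi|^2\gg|\xi|,$$
where the last step uses $\delta\le\frac1{16}$. So $\phi(\xi)\ll e^{-c|\xi|}$. This proves (b).

**Step 5: case (U).** Truncate $\log Z(z)=-\sum\tau_nz^n/n$ at $n_0=(\log a)^2/\delta$. On the circle $|w-\delta|=3\delta/4$ we have $|1-w|\le1-\delta/4$. By (F5), the discarded part of $X_1$ has mean square at most
$$\delta^2\sum_{n>n_0}n(1-\delta/4)^{2n-2},$$
which is negligible. Cauchy's formula gives the analogue of (3).

The retained part has variance $O(1)$. By (F5), all moments of the truncated series up to order $a/\log^2a$ are exactly Gaussian. So the arguments of Steps 2 and 3 prove (a). They also reduce (b) to the case in which $\log Z$ is replaced by the Gaussian series with covariance $-\log(1-z\bar z')$.

For that series, the covariance matrix of $(X_j)$ at $w=\delta(1+iu)$ is
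$$\partial_\alpha^i\partial_\beta^j\log\frac1{2+\alpha+\beta-\delta(1+\alpha)(1+\beta)}\Big|_{\alpha=iu,\ \beta=-iu}=\Sigma_{ij}+O(\delta).$$
This matrix is continuous on $0\le\delta\le\frac1{16}$, $|u|\le\frac18$. It is positive definite at $\delta=0$. It is also positive definite for $\delta>0$, because the first $J$ derivatives at a point are linearly independent functionals on the span of $z,\dots,z^J$. By compactness it is uniformly positive definite, and (b) follows. ∎

## 4. A bound that covers the exceptional events

We begin with a standard estimate of Cartan type.

**Lemma 6.** Let $g$ be holomorphic with $|g|\le1$ in a disc of radius $2r$. Let $\mathcal D$ be the concentric closed disc of radius $r$, and suppose $\max_{\mathcal D}|g|\ge e^{-H}$. Then $g$ has $O(H)$ zeros in $\mathcal D$. For every segment $\ell\subset\mathcal D$ and every $p\ge1$,
$$\big\langle|\log|g||^p\big\rangle_\ell^{1/p}\ll_pH\log(4r/|\ell|).$$

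*Proof.* Rescale so that the larger disc is the unit disc. The Blaschke factorisation gives $-\log|g|=h+\sum_\omega G(\cdot,\omega)$. Here $h\ge0$ is harmonic, $\omega$ runs over the zeros of $g$, and
$$G(w,\omega)=\log\Big|\frac{1-\bar\omega w}{w-\omega}\Big|=\tfrac12\log\Big(1+\frac{(1-|w|^2)(1-|\omega|^2)}{|w-\omega|^2}\Big).$$
On $\mathcal D$ we have $G\gg1-|\omega|$. Evaluating at a point where $|g|\ge e^{-H}$ gives $\sum(1-|\omega|)\ll H$, which proves the first claim. Harnack's inequality gives $h\ll H$ on $\mathcal D$.

If $|\omega|\ge\frac34$, then $G\ll1-|\omega|$ on $\mathcal D$. For each of the other $O(H)$ zeros, use $G\le\log(2/|w-\omega|)$, whose $L^p$ mean on $\ell$ is $O_p(\log(2/|\ell|))$. Minkowski's inequality completes the proof. ∎

**Lemma 7.** There is $a_0=a_0(k)\ge8$ such that the following holds for $a_0/L\le\delta\le\frac12$. Let $n$ be the number of zeros of $F^{(k)}$ in $|w|\le2\delta$. Let $\ell$ be a segment in that disc, of length at least $\lambda\delta$. Then
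$$\mathbb E\,n^2\ll a^2,\qquad\mathbb E\big\langle\log^2|Y_k|\big\rangle_\ell\ll_\lambda a^2 .$$

*Proof.* Put $\mathcal M(r)=\max_{|w|\le r}|F(w)|$, and let $a_0/L\le r\le1$.

**Step 1: growth.** We claim that, for an absolute constant $K$,
$$\mathcal M(4r)\le e^{KrL}\mathcal M(r).\tag6$$
This holds always if $r>\frac12$, and with probability $1-O_A((rL)^{-A})$ if $r\le\frac12$.

For $r>\frac12$, note that $\mathcal M(4)\le e^{O(L)}$ and $|F(\frac12)|\ge e^{-O(L)}$. The second bound follows from $|\zeta(1+it)|\gg L^{-7}$ in case (Z), and from $|Z(\frac12)|\ge2^{-N}$ in case (U).

Now let $r\le\frac12$. By Lemma 5(a) at scale $r$, we may assume $|F'/F(r)|\le L$. We show that, with the required probability, the zeros $\omega$ of $F$ satisfy
$$\sum_\omega|r-\omega|^{-2}\ll L/r.\tag7$$
In case (U), let $u_j$ be the eigenvalues and put $z=1-r$. Then (7) follows from
$$(1-z^2)\sum_j|u_j-z|^{-2}=N-2\operatorname{Re}\big(zZ'(z)/Z(z)\big).$$

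In case (Z), put $s=\frac12+r+it$. The trivial zeros contribute $O(1/T)$ to (7). The partial fraction expansion of $\zeta'/\zeta$ gives
$$\sum_\rho\frac{\frac12+r-\beta}{|s-\rho|^2}=\operatorname{Re}\frac{\zeta'}\zeta(s)+\frac L2+O(1)\ll L.$$
Hence $\frac34r\sum_\rho|s-\rho|^{-2}\le O(L)+E$, where
$$E=\sum_{\beta>1/2+r/4}\frac{\beta-\frac12}{|s-\rho|^{2}}.$$
By (2) and (F1), $\mathbb E[\mathbf 1_{\mathcal B_r^c}E]\ll Le^{-rL/16}$. So $E\le L$ with the required probability, and (7) follows.

Apply Hadamard's factorisation, centred at $w=r$, to $F$. In case (Z), first multiply $F$ by $w-\frac12+it$ to remove the pole. Since $|(1+h)e^{-h}|\le e^{|h|^2/2}$ for all complex $h$, we obtain for $|w|\le4r$
$$\log\Big|\frac{F(w)}{F(r)}\Big|\le5r\Big|\frac{F'}F(r)\Big|+\frac{25r^2}2\sum_\omega|r-\omega|^{-2}+O(1)\ll rL .$$
This proves the claim.

**Step 2: $F$ is not close to a polynomial of degree less than $k$.** We claim that always
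$$E_k:=r^k\max_{|w|\le r}|F^{(k)}(w)|\gg\mathcal M(r).\tag8$$
For real $w\in[r/4,r/2]$, the functional equation gives $|F(w)|\ll T^{-w}|F(-w)|$ in case (Z). In case (U) it gives $|F(w)|=(1-w)^N|F(-w/(1-w))|$. In both cases $|F|\ll e^{-rL/4}\mathcal M(r)$ on this interval.

The Taylor polynomial of $F$ at $0$ of degree $k-1$ differs from $F$ by at most $E_k$ on $|w|\le r$. By equivalence of norms, its maximum on that disc is $O_k(1)$ times its maximum on $[r/4,r/2]$. Therefore
$$\mathcal M(r)\ll_kE_k+e^{-rL/4}\mathcal M(r).$$
This gives (8) once $a_0$ is large enough.

**Step 3: a random radius.** In the spirit of Selberg's $\sigma_{x,t}$, let $R$ be the least of $2\delta,4\delta,8\delta,\dots$ that satisfies (6). By Step 1, $R\le1$ and $\mathbb P(R>2^j\delta)\ll_A2^{-jA}$. So every moment of $R/\delta$ is bounded.

For a small constant $c=c(k)>0$, put
$$g_0=F/\mathcal M(4R),\qquad g_1=cR^kF^{(k)}/\mathcal M(4R).$$
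By Cauchy's estimates, (6) and (8), both functions satisfy Lemma 6 with $r=R$ and $H\ll RL=aR/\delta$. Since $Y_k=c^{-1}(\delta/R)^kg_1/g_0$, we get
$$n\ll aR/\delta,\qquad\langle\log^2|Y_k|\rangle_\ell^{1/2}\ll_\lambda a(R/\delta)^2.$$
Square and take expectations. ∎

## 5. The mean of the logarithm

Take $J=k$ in §3 and put $C_k=\int_{\mathbb C^k}f_0\log|B_k|$.

**Proposition 8.** For $a_0/L\le\delta\le\frac1{16}$,
$$\mathbb E\big\langle\log|F^{(k)}/F|\big\rangle_{\ell_\delta}=-k\log\delta+C_k+O(\kappa^{1-\varepsilon}).$$

*Proof.* We must show that $\mathbb E\langle\log|Y_k|\rangle_{\ell_\delta}=C_k+O(\kappa^{1-\varepsilon})$. By Lemma 7 we may assume that $a$ is large. Fix $J\ge k$ and a small $\eta>0$. In exponents, $O(\eta)$ has a constant depending only on $J$. Put
$$M=a^\eta,\qquad\Delta=a^{-1/2+\eta},\qquad\varrho=M^{J+1}\Delta .$$
Let $w$ be either a fixed point of $\ell_\delta$, or a uniform point of $\ell_\delta$ independent of $F$. In both cases Lemma 5(b) applies to $X=(X_j(w))_{j\le J}$.

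**Step 1: smoothing.** Let $V\in\mathbb C^J$ be an independent random vector with a radial Schwartz density, whose characteristic function $\psi_V$ is supported in the unit ball. For example, take the normalised square of the Fourier transform of a real radial bump function. Note that $\psi_V(\xi)=1+O(|\xi|^2)$.

The vector $X^*=X+\Delta V$ has characteristic function $\psi(\xi)\psi_V(\Delta\xi)$. By Lemma 5(b) and $\Delta^2\le\kappa^{1-2\eta}$, for all $\xi$,
$$\psi(\xi)\psi_V(\Delta\xi)-\psi_0(\xi)\ll\min\big((1+|\xi|)^{-A},\ \kappa^{1-2\eta}(1+|\xi|)^3\big).$$
Apply Fourier inversion and split the integral at $|\xi|=\kappa^{-\eta}$. This shows that $X^*$ has a density $f^*$ with
$$\sup f^*\ll1,\qquad\sup|f^*-f_0|\ll\kappa^{1-O(\eta)}.\tag9$$

**Step 2: consecutive derivatives are rarely all small.** The event $\mathcal T=\{S\le M,\ |V|\le M\}$ fails with negligible probability. On $\mathcal T$, Cauchy's estimates give $|X|\ll S\le M$. Since $B_j$ has degree at most $J$ and $a$ is large, on $\mathcal T$ we have
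$$|B_j(X+z\Delta V)-B_j(X)|\le\varrho/2\qquad(|z|\le1,\ j\le J).\tag{10}$$

Consider the set of $x$ with $|x|\ll M$ and $|B_j(x)|\le2\varrho$ for $k\le j\le J$. Integrating successively in $x_J,\dots,x_k$ shows that its volume is $O(M^{2k}\varrho^{2(J-k+1)})$. By (9) and (10),
$$\mathbb P\Big(\max_{k\le j\le J}|Y_j(w)|\le\varrho\Big)\ll a^{-(J-k+1)+O(\eta)}.\tag{11}$$
In particular, taking $J=k+4$, $w=\delta$ and $\eta$ small,
$$\mathbb P\Big(\max_{k\le j\le k+4}|Y_j(\delta)|\le a^{-1/2}\Big)\ll a^{-4}.\tag{12}$$

**Step 3: uniform integrability.** From now on $J=k$, the point $w$ is uniform on $\ell_\delta$, and $Y_k=Y_k(w)$. Let $\mathcal G$ be the event that $S\le M$ and that the event in (12) fails. Then $\mathbb P(\mathcal G^c)\ll a^{-4}$. Lemma 7 and the Cauchy–Schwarz inequality give
$$\mathbb E[\mathbf 1_{\mathcal G^c}|\log|Y_k||]\ll a^{-1}.$$

On $\mathcal G$ we have $|\log|F/F(\delta)||\le M$ in the disc of radius $\delta/2$ about $\delta$. So $g=\delta^kF^{(k)}/F(\delta)$ is $O(e^M)$ in the concentric disc of radius $\delta/4$. Its maximum on the disc of radius $\delta/8$ is $\gg a^{-1/2}$, by Cauchy's estimates and the identity $\delta^{j-k}g^{(j-k)}(\delta)=Y_j(\delta)$.

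Lemma 6, with $H\ll M+\log a\ll M$, now gives $\mathbb E[\mathbf 1_{\mathcal G}|\log|Y_k||^p]\ll_pM^p$. By Hölder's inequality, for every event $\mathcal E$,
$$\mathbb E\big[\mathbf 1_{\mathcal E}|\log|Y_k||\big]\ll M\,\mathbb P(\mathcal E)^{1-\eta}+a^{-1}.\tag{13}$$

**Step 4: evaluation.** Let $\mathcal H=\mathcal T\cap\{|Y_k|>\varrho\}$. By (11), $\mathbb P(\mathcal H^c)\ll a^{-1+O(\eta)}$. By (13), the event $\mathcal H^c$ contributes $O(a^{-1+O(\eta)})$ to $\mathbb E\log|Y_k|$.

On $\mathcal H$, (10) shows that $z\mapsto\log|B_k(X+z\Delta V)|$ is harmonic on the closed unit disc. Both $\mathcal H$ and the law of $V$ are invariant under $V\mapsto e^{i\vartheta}V$. So the mean value property gives
$$\mathbb E[\mathbf 1_{\mathcal H}\log|Y_k|]=\mathbb E[\mathbf 1_{\mathcal H}\log|B_k(X^*)|]=\int\tilde f\log|B_k|,$$
where $\tilde f$ is the density of the measure $\mathbb P(\mathcal H\cap\{X^*\in\cdot\})$. We have $0\le\tilde f\le f^*$ and $\int(f^*-\tilde f)=\mathbb P(\mathcal H^c)$.

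On $\mathcal H$ we have $|X^*|\ll S+1$ and $S\le a$. Lemma 5(a) therefore gives
$$\int_{|x|>R}(\tilde f+f_0)\ll_AR^{-A}\qquad(R\ge1).\tag{14}$$
Use (9) on $|x|\le\kappa^{-\eta}$ and (14) outside this ball. This gives $\|\tilde f-f_0\|_1\ll\kappa^{1-O(\eta)}$.

Integrating first in $x_k$ gives $\int_{|x|\le R}|\log|B_k||^p\ll_pR^{2k+1}$ for $R\ge1$. Now apply Cauchy–Schwarz on dyadic shells, using (14) and the boundedness of $\tilde f+f_0$. This yields $\int(\tilde f+f_0)|\log|B_k||^p\ll_p1$. By Hölder's inequality,
$$\int|\tilde f-f_0|\,\big|\log|B_k|\big|\ll\|\tilde f-f_0\|_1^{1-\eta}\ll\kappa^{1-O(\eta)}.$$
Choosing $\eta$ small in terms of $\varepsilon$ completes the proof. ∎

## 6. Proofs of Theorems 1 and 3

For bounded $a$, both theorems follow from the total number of zeros. So let $a$ be large.

### Zeros of $\zeta^{(k)}$ to the right of the line

Let $\nu(y)$ be $2\pi/T$ times the number of zeros with $\beta_k>\frac12+y$ and $T<\gamma_k\le2T$. Put $\Phi(\delta)=\int_\delta^\infty\nu(y)\,dy$.

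Apply (F3) to both choices of $G$ on $[T+\delta u,2T+\delta u]$. Subtract, and average over $|u|\le\frac18$. By (1) and (F4), moving the endpoints costs $O(L)$. By (F1), the zeros of $\zeta$ contribute $O(Te^{-a/4})$. Hence
$$\Phi(\delta)=\mathbb E\big\langle\log|F^{(k)}/F|\big\rangle_{\ell_\delta}+(\tfrac12+\delta)\log2-k\log\log2+O(e^{-a/4}+L/T).\tag{15}$$
Under RH, (15) holds for all $0<\delta\le\frac12$ without the term $e^{-a/4}$.

Proposition 8 now gives, for a constant $C_k'$,
$$\Phi(\delta)=-k\log\delta+\delta\log2+C_k'+O(\kappa^{1-\varepsilon}).$$
Put $h=\kappa^{1/2}\le\frac12$. Since $\nu$ is nonincreasing,
$$\frac{\Phi(\delta)-\Phi(\delta+h\delta)}{h\delta}\le\nu(\delta)\le\frac{\Phi(\delta-h\delta)-\Phi(\delta)}{h\delta}.\tag{16}$$
Both bounds equal $\frac k\delta(1+O(h+\delta+\kappa^{1-\varepsilon}/h))$. Thus
$$\nu(\delta)=\frac k\delta\big(1+O(\kappa^{1/2-\varepsilon})\big).$$
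Sum over the dyadic ranges of heights between $\sqrt T$ and $T$, and bound the remaining zeros by (1). After renaming $\varepsilon$, this is the formula for $N_k^+$.

### Zeros of $\zeta^{(k)}$ to the left of the line

Let $\delta\le\frac12$. The functional equation gives
$$\frac{F'}F(w)=-L-\overline{\frac{F'}F(-\bar w)}+O(1)\qquad(|w|\le1).$$
Suppose $S\le a^{1/2}$. Then $F\ne0$ and $X_1=-a+O(a^{1/2})$ on $|w+\delta|\le\delta/2$. On $|w+\delta|\le\delta/3$, Cauchy's estimates give $X_j\ll a^{1/2}$ for $j\ge2$. Hence $Y_k=(-a)^k(1+O(a^{-1/2}))\ne0$ there.

By Lemma 5(a), Lemma 7 and Cauchy–Schwarz, the expected number of zeros of $F^{(k)}$ in $|w+\delta|\le\delta/3$ is therefore negligible.

A zero with $|\beta_k-\frac12+\delta|\le\delta/4$ lies in this disc whenever $|t-\gamma_k|\le\delta/5$. So the number of such zeros with $T<\gamma_k\le2T$ is $O(a^{-A}T/\delta)=O(a^{-A}TL)$.

Apply this bound at each scale $\frac12(\frac23)^j$, $j\ge0$, that is at least $\delta/2$. The corresponding strips cover $-\frac18\le\beta_k<\frac12-\delta$, and the bounds form a geometric series. Together with (F4) and a dyadic sum over heights, this proves the estimate for $N_k^-$. Theorem 1 follows. ∎

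### Zeros of $Z^{(k)}$

Now let $\nu(y)$ be the expected number of zeros of $Z^{(k)}$ in $|z|<e^{-y}$, and put $\Phi(y)=\mathbb E\log|Z^{(k)}(e^{-y})|$. Rotation invariance and Jensen's formula give $\mathbb E\log|Z(z)|=0$ for $|z|<1$, and
$$\Phi(y_1)-\Phi(y_2)=\int_{y_1}^{y_2}\nu(y)\,dy.\tag{17}$$

For $w\in\ell_\delta$ we have $|1-w|=e^{-y}$ with $\delta\le y\le\delta+\delta^2$. So the left side of Proposition 8 lies between $\Phi(\delta+\delta^2)$ and $\Phi(\delta)$. Since $\kappa\ge\delta$ in case (U), it follows that
$$\Phi(\delta)=-k\log\delta+C_k+O(\kappa^{1-\varepsilon}).$$
Applying (16) at the point $-\log(1-\delta)$ proves Theorem 3. ∎

## 7. The limiting law: proof of Theorem 4

Here $k=1$. Let
$$\Pi(z)=\lim_{R\to\infty}\prod_{|y|<R}(1-z/y),\qquad\Omega(w)=e^{-w/2}\,\Pi(iw/2\pi),$$
where $y$ runs over the sine process. The entire function $\Pi$ is real on $\mathbb R$, and its zeros are almost surely simple. We use the following known convergence in distribution, for the topology of locally uniform convergence:
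$$F(w/L)/F(0)\longrightarrow\Omega(w).\tag{18}$$

In case (U), this is the theorem of Chhaibi, Najnudel and Nikeghbali [CNN] that $Z(e^{2\pi iz/N})/Z(1)\to e^{i\pi z}\Pi(z)$.

In case (Z), assume RH and the GUE hypothesis. Sodin [S, Corollary 2.3] proves that the ratio of the completed zeta function at $\frac12+i(t+2\pi z/L)$ and at $\frac12+it$ tends to $\Pi(z)$, for $t$ uniform in $[0,T]$. The range $[T,2T]$ follows by subtraction. Stirling's formula and the reflection symmetry of the sine process then give (18).

**Step 1: logarithmic means.** Fix $b>0$. Lemma 7, with $\delta=\max(a_0,b)/L$, bounds the second moment of $\log|F'/(LF)|$ at a uniform point of $\ell_{b/L}$. So (18) implies
$$\mathbb E\big\langle\log|F'/(LF)|\big\rangle_{\ell_{b/L}}\longrightarrow I(b):=\mathbb E\big\langle\log|\Omega'/\Omega|\big\rangle_{\ell_b}.\tag{19}$$

Put $I_N(b)=\mathbb E\log|N^{-1}(Z'/Z)(e^{-b/N})|$. By (17), $I_N$ is $1$-Lipschitz, and wherever it is differentiable
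$$-I_N'(b)=N^{-1}\,\mathbb E\,\#\{z':Z'(z')=0,\ |z'|<e^{-b/N}\}.\tag{20}$$
In case (U), the left side of (19) is $I_N(b)+O_b(1/N)$. Hence $I_N\to I$ pointwise.

**Step 2: smoothness.** Let $b$ range over a compact interval in $(0,\infty)$. We show that $I_N^{(n)}\ll_n1$ for each $n\ge1$ and all $N\ge N_0(n)$.

Write the eigenvalues as $e^{ix_j/N}$ with $|x_j|\le\pi N$, and put
$$g_b(x)=\frac1{N(e^{(b+ix)/N}-1)},\qquad W_b=\sum_jg_b(x_j),\qquad\psi(\xi,b)=\mathbb Ee^{i\operatorname{Re}(\xi W_b)}\quad(\xi\in\mathbb C).$$
Then $I_N(b)=\mathbb E\log|W_b|+b/N$.

*Moments.* Each $\partial_b^ng_b$ is $O((1+|x|)^{-1})$ and has integral zero over $[-\pi N,\pi N]$. For real $h$ with integral zero, Heine's identity expresses $\mathbb Ee^{\sum h(x_j)}$ as the determinant of a positive definite Toeplitz matrix. Hadamard's inequality then gives
$$\mathbb Ee^{\sum h(x_j)}\le\Big(\frac1{2\pi N}\int e^h\Big)^N\le\exp\Big(\frac1{2\pi}\int(e^h-1-h)\Big).$$
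So all moments of $\partial_b^nW_b$ are bounded, and $\partial_b^n\psi\ll(1+|\xi|)^n$.

*Decay of $\psi$.* Let $|\xi|$ be large and put $f=\operatorname{Re}(\xi g_b)$. By Heine's identity, $\psi=\det\mathsf T$. Here $\mathsf T$ is the compression of multiplication by $e^{if}$ to the span of $e^{imx/N}$, $0\le m<N$, in $L^2([-\pi N,\pi N],dx/2\pi)$. It is a contraction.

The functions
$$e_j(x)=\frac1N\sum_{m=0}^{N-1}e^{im(x-2\pi j)/N},\qquad0\le j<N,$$
form an orthonormal basis of this span. They satisfy $|e_j|,|e_j'|\le1$ and $e_j\ll_j(1+|x|)^{-1}$. With $R=|\xi|^{1/8}$, it follows that
$$\|\mathsf Te_j\|\ll_jR^{-1/2}+\max_{0\le m<N}\Big|\int_{|x|\le\min(R,\pi N)}e_j(x)\,e^{i(f(x)-mx/N)}\,dx\Big|.$$

For $z=e^{-b/N}$ and $u=e^{ix/N}$ we have
$$g_b(x)=\frac{z^2}{N(1-z^2)}+\frac z{N(1-z^2)}\cdot\frac{1-zu}{u-z}.$$
The last fraction equals $e^{-i\varphi(x)}$, where $\varphi$ increases by $2\pi$ in total and $\varphi'\asymp(1+x^2)^{-1}$. So $|f'|\asymp|\xi|\,\varphi'\,|\sin(\varphi-\arg\xi)|$.

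Within $|x|\le R$, the set where this sine has modulus at most $|\xi|^{-1/2}$ consists of $O(1)$ intervals, of total length $O(|\xi|^{-1/4})$. On the rest, $|f'-m/N|\gg|\xi|^{1/4}$. Also $f'$ has $O(1)$ intervals of monotonicity, being a rational function of $u$ of bounded degree.

The first derivative test bounds the integral by $O(R|\xi|^{-1/4})$. Thus $\|\mathsf Te_j\|\ll_j|\xi|^{-1/16}$. Hadamard's inequality gives $\psi\ll_n|\xi|^{-n/16}$ for $N\ge n$.

*Derivatives of $I_N$.* Apply, in the variable $b$, the interpolation inequality
$$\|v^{(n)}\|_\infty\ll\|v\|_\infty+\|v\|_\infty^{1/2}\|v^{(2n)}\|_\infty^{1/2}.$$
It gives $\partial_b^n\psi\ll(1+|\xi|)^{-3}$ for $N\ge N_0(n)$. Now use the identities
$$\log|W|=\frac12\int_0^\infty\big(e^{-y}-e^{-y|W|^2}\big)\frac{dy}y,\qquad\mathbb Ee^{-y|W_b|^2}=\frac1{4\pi y}\int_{\mathbb C}e^{-|\xi|^2/4y}\,\psi(\xi,b)\,d^2\xi .$$
For $n\ge1$, the derivative $\partial_b^n\mathbb Ee^{-y|W_b|^2}$ is $O(y)$ for $y\le1$, by the moment bounds. It is $O(1/y)$ for $y\ge1$, by the second identity. The first identity then gives $I_N^{(n)}\ll1$.

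By the Arzelà–Ascoli theorem, $I$ is smooth and $I_N^{(n)}\to I^{(n)}$ locally uniformly. By (20), the variable $-N\log|z'|$ has density $\frac N{N-1}I_N''$. Changing variables, we conclude that
$$Q(\cdot\,;N)\longrightarrow Q:=I''$$
locally uniformly. Theorem 3 gives $-I'(b)=1/b+O(b^{-3/2+\varepsilon})$ for $b\ge1$. In particular $I'(\infty)=0$, so $\int_b^\infty Q=-I'(b)$. This proves the tail estimate.

**Step 3: no mass is lost at $0$.** We have
$$\Omega'(w)=e^{-w/2}\Big(\frac i{2\pi}\Pi'-\frac12\Pi\Big)(iw/2\pi).$$
On $\mathbb R$, the functions $\Pi$ and $\Pi'$ are real and have no common zero. So $\Omega'$ has no zero on the imaginary axis.

Consider the zeros of $w\mapsto F'(w/N)$ in the rectangle $|\operatorname{Re}w|\le2b$, $|\operatorname{Im}w|\le2$. By (18), the probability that there is one tends to $0$ as $N\to\infty$ and then $b\to0$. By Lemma 7 and Cauchy–Schwarz, so does their expected number.

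For large $N$, the annulus $1-b/N\le|z|\le1$ is covered by $4N$ rotations of the image of this rectangle under $z=1-w/N$. All zeros of $Z'$ lie in $|z|\le1$. Hence $1+I'(b)\to0$ as $b\to0$. This proves $\int_0^\infty Q=1$.

**Step 4: positivity.** We adapt Zhang's argument [Z] that a small gap forces a nearby critical point. We have $\operatorname{Re}(zZ'/Z)<N/2$ in the unit disc, with equality on the circle. So
$$\mathsf b(z)=\frac{zZ'(z)}{zZ'(z)-NZ(z)}$$
is a finite Blaschke product. Almost surely the eigenvalues are distinct, and then the zeros $\omega$ of $\mathsf b$ are $0$ and the zeros of $Z'$. At each eigenvalue, $\mathsf b=1$ and $|\mathsf b'|=N$. On the circle, $\arg\mathsf b$ increases at the rate
$$|\mathsf b'(z)|=\sum_\omega\frac{1-|\omega|^2}{|z-\omega|^2}.$$

Suppose that eigenvalues $u,u'$ bound an arc of length $g<1/N$. If no $\omega$ were within $2g$ of $u$, then $|\mathsf b'|\le4N$ on the arc. The argument of $\mathsf b$ would then increase by less than $4$ along it. This is impossible, because the increase is a positive multiple of $2\pi$.

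Fix $b\le1$. By the sine process limit, two eigenvalues lie in $|\arg z|<b/(5N)$ with probability bounded below as $N\to\infty$. In that event $Z'$ has a zero in $|z-1|\le b/N$. This disc has $\gg N$ disjoint rotations, so $\int_0^bQ>0$. Part (i) is proved.

**Step 5: the zeta function.** Assume RH and the GUE hypothesis, and let $\Phi,\nu$ be as in (15). By (15) and (19), for each $b>0$,
$$\Phi(b/L)=\log L+\tfrac12\log2-\log\log2+I(b)+o(1).$$
The left side is convex in $b$, and $I$ is continuously differentiable. Therefore $L^{-1}\nu(b/L)\to-I'(b)$, locally uniformly in $b$.

Summing over dyadic ranges of heights and using (1), we obtain $N_1^+(b/\log T,T)/N_1(T)\to-I'(b)$. Hence
$$m^\pm(b)=1+I'(b)=\int_0^bQ .$$
This proves (ii). ∎
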